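\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{questionx}[theoremx]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\cA}{\mathscr A}
\newcommand{\cD}{\mathscr D}
\newcommand{\cJ}{\mathscr J}
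\newcommand{\cN}{\mathscr N}
\newcommand{\cT}{\mathscr T}
\newcommand{\cU}{\mathscr U}
\newcommand{\bD}{\mathbf D}
\newcommand{\bT}{\mathbf T}
\newcommand{\Cech}{\check C}
\newcommand{\newLyu}{\widetilde\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\InjDim}{inj.dim}

\begin{document}

\title[Finiteness of local cohomology up to bounded torsion]{Finiteness of local cohomology up to bounded torsion\\ in ramified mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Local cohomology modules of a regular local ring of mixed characteristic $p$ can have infinitely many associated primes, infinite Bass numbers, and injective dimension larger than the dimension of their support. We prove that bounded $p$-torsion is the only cause of these failures. Over any complete regular local ring of mixed characteristic, ramified or not, each local cohomology module agrees, up to a kernel and cokernel killed by a power of $p$, with a module that has none of these defects. The main step is a version of Kashiwara's theorem for hypersurfaces that are regular but not smooth. We also characterize the complete local rings of characteristic $p$ whose standard and mixed characteristic Lyubeznik numbers agree locally.
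\end{abstract}

\maketitle

\section{Introduction}

A local cohomology module $H^j_I(R)$ of a regular ring is rarely finitely generated, yet its injective resolution is often small. The following properties of a module $G$ over a local ring $(R,\m)$ make this precise.
\begin{enumerate}
\item\label{F1} $G$ has finitely many associated primes.
\item\label{F2} Every Bass number of $G$ is finite.
\item\label{F3} Either $G=0$, or $\InjDim_R G\le\dim\Supp_R G$.
\item\label{F4} $H^i_\m(G)$ is injective for every $i$.
\end{enumerate}

If $R$ is regular and contains a field, then $H^j_I(R)$ has all four properties, by the work of Huneke and Sharp \cite{HS} and of Lyubeznik \cite{Lyu93}. Huneke and Lyubeznik asked whether these results extend to all regular local rings \cite{Hun,Lyu93,Lyu00}. In unramified mixed characteristic, \eqref{F1} and \eqref{F2} hold \cite{Lyu00}, and the bound in \eqref{F3} is off by at most one \cite{Zhou}. Property \eqref{F1} also holds for smooth $\ZZ$-algebras \cite{BBLSZ}, and for excellent locally unramified regular rings of finite dimension \cite{Mur}. In general, however, all four properties fail. Hern\'andez, N\'u\~nez-Betancourt, P\'erez, and Witt gave an unramified counterexample to \eqref{F3} and \eqref{F4} \cite{HNPW}, and Ma recently built on it to obtain ramified counterexamples to \eqref{F1} and \eqref{F2} \cite{Ma}.

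Our first goal is to prove a form of \eqref{F1}--\eqref{F4} that holds with no restriction on ramification. Our second is to show that, for ideals containing $p$, the failure of the original form is detected by Lyubeznik numbers.

\subsection{Finiteness up to bounded torsion}

The modules in these counterexamples are killed by the residue characteristic $p$ \cite{DSZ,Ma}. Call a homomorphism an \emph{isogeny} if a single power of $p$ kills its kernel and cokernel. An isogeny has an inverse up to a power of $p$, so being isogenous is an equivalence relation, and additive functors preserve it.

\begin{questionx}\label{Q}
Do the local cohomology modules of a regular local ring of mixed characteristic satisfy \eqref{F1}--\eqref{F4} up to isogeny?
\end{questionx}

This cannot be decided by inverting $p$, which destroys all $p$-torsion, and all of $H^j_I(R)$ when $p\in I$. Our main result is an affirmative answer for complete rings.

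\begin{theoremx}[cf.\ Theorems \ref{good} and \ref{iterated}]\label{Main}
Let $(R,\m)$ be a complete regular local ring of mixed characteristic, and let $I$ be any ideal of $R$.
\begin{enumerate}
\item[(i)] Each $H^j_I(R)$ is isogenous to an $R$-module satisfying \eqref{F1}, \eqref{F2}, and \eqref{F3}.
\item[(ii)] Each $H^i_\m H^j_I(R)$ is isogenous to a finite direct sum of copies of the injective hull of $R/\m$. The number of copies depends only on $R/I$, $i$, and $\dim R-j$.
\end{enumerate}
\end{theoremx}

We use completeness to construct the module in (i). For associated primes it can be dropped, and there is also a global statement.

\begin{theoremx}\label{Ass}
Let $R$ be a regular local ring, or a regular finitely generated $\ZZ$-algebra. Then each $H^j_I(R)$ has a submodule $Q$, killed by a nonzero integer, such that $H^j_I(R)/Q$ has finitely many associated primes.
\end{theoremx}

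\subsection{Kashiwara's theorem for regular hypersurfaces}

A complete regular local ring of mixed characteristic has the form $R=S/fS$, with $S$ regular and unramified. If $J\subseteq S$ is the preimage of $I$, there is an exact sequence
\begin{equation}\label{basic}
0\to H^j_J(S)/fH^j_J(S)\to H^j_I(R)\to\Hom_S(R,H^{j+1}_J(S))\to0.
\end{equation}
When $f$ is a variable, the first term vanishes. This is an instance of Kashiwara's theorem on $D$-modules supported on a smooth subvariety. For singular hypersurfaces the first term is a well-known source of pathologies \cite{Har}. A ramified regular ring lies between these two cases: it is nonsingular, but no derivative of $f$ is a unit.

\begin{theoremx}[cf.\ Theorem \ref{complete}]\label{Kash}
Let $S$ be a complete unramified regular local ring of mixed characteristic $p$, let $J$ be an ideal, and let $0\ne f\in J$ be such that $S/fS$ is regular. Then, for some $N$, the module $H^j_J(S)$ has a submodule that contains $p^NH^j_J(S)$ and on which $f$ acts surjectively. In particular, the surjection in \eqref{basic} is an isogeny.
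\end{theoremx}

If $p\in J$, a lift of Frobenius acts on $H^j_J(S)$, and the proof is short (Corollary \ref{vertical}). In general no lift of Frobenius preserves $\mathbb V(J)$. We construct a module that maps to $H^j_J(S)$, is divisible by $f$, and carries enough of a Frobenius structure to control the cokernel.

Several ideas in this argument come from elsewhere. The use of Frobenius in Section \ref{criterion} is modeled on the proof that torsion in a Breuil--Kisin module is killed by a power of $p$ \cite[Proposition 4.3]{BMS}. Section \ref{covers} uses the prismatic envelopes of Bhatt and Scholze \cite{BS}, together with the Higgs and Sen operators on their reductions, as in \cite{BL,BL2,MW}. It also uses Gabber's observation, from his proof of the nonnegativity of intersection multiplicities, that ramification forces certain normal bundles to be globally generated \cite{Ber}.

\subsection{The agreement of Lyubeznik numbers}

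Let $A$ be a complete local ring of characteristic $p$, written as $R/I$ with $R$ regular local. The $i$-th Bass number of $H^{\dim R-j}_I(R)$ at the maximal ideal is the \emph{Lyubeznik number} $\lambda_{i,j}(A)$ if $R$ has characteristic $p$ \cite{Lyu93}. It is the \emph{mixed characteristic Lyubeznik number} $\newLyu_{i,j}(A)$ if $R$ is unramified of mixed characteristic \cite{NW}. For other local rings one first completes. Question A of \cite{HNPW} asks when the two families agree, and that paper proves local agreement for almost all reductions of a finitely generated $\ZZ$-algebra. We characterize local agreement.

\begin{theoremx}[cf.\ Theorem \ref{agreement}]\label{Numbers}
For a complete local ring $A$ of characteristic $p$, the following are equivalent.
\begin{enumerate}
\item[(i)] $\lambda_{i,j}(A_\p)=\newLyu_{i,j}(A_\p)$ for all $i,j$ and all primes $\p$.
\item[(ii)] Whenever $R$ is a complete regular local ring and $R/I$ is a power series ring over $A$, every $H^j_I(R)$ satisfies \eqref{F1}, \eqref{F2}, and \eqref{F3}.
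\end{enumerate}
\end{theoremx}

Our method has one more consequence, which concerns unramified rings: the local cohomology classes that lift to characteristic zero are stable under Frobenius. The proof is in Section \ref{kashiwara}.

\begin{theoremx}\label{Fmod}
Let $S$ be a regular ring in which the prime integer $p$ is a nonzerodivisor, and suppose that $S/pS$ is regular. For every ideal $J$, the image of $H^j_J(S)\to H^j_J(S/pS)$ is an $F$-submodule. Hence the kernel and cokernel of $p$ on $H^j_J(S)$ are $F$-finite $F$-modules.
\end{theoremx}

\section{$D$-modules and Frobenius lifts}

This section fixes notation and collects some elementary facts. For a module $M$ and a ring element $g$, we write $M[g]$ for the kernel of $g$ on $M$, and $M_\QQ$ for $M[1/p]$. We say that $M$ is \emph{$g$-divisible} if $gM=M$, and \emph{$g$-torsion} if each element is killed by some power of $g$.

\subsection{Frobenius lifts and local cohomology}

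\begin{setup}\label{setup}
Let $\kk$ be a perfect field of characteristic $p$, with ring of Witt vectors $W$. The ring $S$ is either $W[[x_1,\dots,x_d]]$, or the $p$-adic completion of an \'etale $W[x_1,\dots,x_d]$-algebra $S_0$. In the second case we call $S$, and the ideals extended from $S_0$, \emph{algebraic}.

Let $\varphi$ be the lift of Frobenius to $S$ with $\varphi(x_i)=x_i^p$. It is finite and free, with basis $x^\alpha$, $0\le\alpha_i<p$. Thus $\varphi^*$ is exact, faithful, and commutes with intersections of submodules. Let $D=\bigoplus_\alpha S\,\partial^{[\alpha]}$, where $\partial^{[\alpha]}=\partial^\alpha/\alpha!$, and let $D_{\le a}$ consist of the operators of order at most $a$.
\end{setup}

\begin{remark}[Pullbacks]\label{pullback}
Let $h\colon\tilde S\to S$ be either $\varphi$, or a homomorphism from an algebraic ring over $\ZZ_p$, and let $\tilde x$ denote the coordinates of $\tilde S$. The pullback $h^*M$ of a $D$-module is a $D$-module, in which $\partial^{[\alpha]}(s\otimes m)$ is the coefficient of $X^\alpha$ in
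\begin{equation}\label{taylor}
s(x+X)\sum_\gamma\big(h(\tilde x)(x+X)-h(\tilde x)(x)\big)^\gamma\otimes\partial^{[\gamma]}m.
\end{equation}
If $h\equiv h'$ modulo $p$ and $M$ is $p$-torsion, then $1\otimes m\mapsto\sum_\gamma(h(\tilde x)-h'(\tilde x))^\gamma\otimes\partial^{[\gamma]}m$ is a natural $D$-linear isomorphism $h^*M\cong h'^*M$. For $M=\tilde S_a\otimes\QQ_p/\ZZ_p$, both sides equal $S_{h(a)}\otimes\QQ_p/\ZZ_p$, and this isomorphism is the identity by Taylor's formula.
\end{remark}

\begin{remark}[$F$-modules]\label{Ffacts}
We use the following results of \cite[Sections 1, 2, and 5]{Lyu97}. Local cohomology modules of a regular ring of characteristic $p$ are $F$-finite. This property passes to $F$-submodules, to quotients, and to pullbacks along maps of regular rings. An $F$-finite module has finite Bass numbers, and its injective dimension is at most the dimension of its support. Over $S/pS$, it has finite length as a $D$-module.

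Frobenius pullback is an autoequivalence of $D$-modules over $S/pS$, so the $D$-module socle of an $F$-module is an $F$-submodule. Hence each simple $D$-subquotient of an $F$-finite module is a direct summand of an $F$-finite module. It follows that the statements on Bass numbers and injective dimension hold for all $D$-subquotients of $F$-finite modules.
\end{remark}

Let $J$ be an ideal of $S$. We use the notation
\[
M=H^j_J(S),\qquad T=M\otimes\QQ_p/\ZZ_p,\qquad \bT=H^{j+1}_{J+pS}(S).
\]
The exact sequence
\begin{equation}\label{les}
H^j_{J+pS}(S)\to M\to M_\QQ\to\bT\to H^{j+1}_J(S)
\end{equation}
identifies $T$ with a $D$-submodule of $\bT$. Since $J+pS$ and $\varphi(J+pS)S$ have the same radical, there is a natural $D$-linear isomorphism $\theta\colon\bT\to\varphi^*\bT$. The connecting map $H^j_J(S/pS)\to\bT[p]$ is a surjection of $F$-modules.

\subsection{Distinguished elements}

Put $\delta(f)=(\varphi(f)-f^p)/p$. We call $f$ \emph{distinguished} if $\delta(f)$ is a unit modulo $(p,f)$. For a prime $\m$ containing $p$, the formulas for $\delta$ of a sum and a product give $\delta(\m^2)\subseteq\m$ and $\delta(p+\m^2)\subseteq1+\m$. Thus elements of $p+\m^2$ are distinguished near $\m$, and $S/fS$ is regular when $f$ is distinguished. By induction on $n\ge1$,
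\begin{equation}\label{phin}
\varphi^n(f)=f^{p^n}+pv_n,\qquad v_n\equiv\delta(f)^{p^{n-1}}\pmod p.
\end{equation}
For distinguished $f$, the element $v_n$ acts invertibly on $f$-torsion modules.

\begin{lemma}\label{rational}
If $f$ is distinguished, then every $f$-torsion $D_\QQ$-module $V$ is $\varphi^n(f)$-divisible for all $n\ge0$.
\end{lemma}

\begin{proof}
For $n\ge1$ this follows from \eqref{phin}. Since $(S/fS)_\QQ$ is regular, the Jacobian criterion provides a derivation $\partial\in D_\QQ$ with $\partial(f)\equiv1$ modulo $f$. If $f^kv=0$ with $k\ge1$, then $f^{k-1}$ kills $k\,\partial(f)v+f\partial v$. By induction on $k$ this element lies in $fV$, and so does $v$.
\end{proof}

\subsection{Modules of finite corank}

A $D$-module $C$ has \emph{finite corank} if it is $p$-torsion and $C[p]$ has finite length over $D$. For example, $\bT$ has finite corank by Remark \ref{Ffacts}.

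\begin{lemma}\label{corank}
A module $C$ of finite corank satisfies the descending chain condition on $D$-submodules. In particular, $p^NC$ is $p$-divisible for $N\gg0$. Finite corank is preserved by subquotients and extensions.
\end{lemma}

\begin{proof}
Attach to $C'\subseteq C$ the sequence of lengths of the modules $C'[p^{n+1}]/C'[p^n]\cong C[p]\cap p^nC'$. This sequence is nonincreasing, and nested submodules with the same sequence are equal. A termwise descending chain of nonincreasing sequences of natural numbers stabilizes, which proves the first assertion.

For the last assertion, only quotients need comment. If $p^NC'$ is $p$-divisible, then $C'[p^N]$ surjects onto $C'/pC'$. Hence $C'/pC'$ has finite length, and so does $(C/C')[p]$.
\end{proof}

We say that a $D$-module $C$ is \emph{weakly $f$-divisible} if there is an $N$ with $p^NC\subseteq f^kC$ for all $k$. This property passes to quotients and extensions. We say that $C$ is \emph{almost $f$-divisible} if, for some $N$, it has an $f$-divisible $D$-submodule containing $p^NC$. Note that $\bigcap_kf^kC$ is always a $D$-submodule, because $\partial^{[\alpha]}f^{k+|\alpha|}C\subseteq f^kC$.

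\begin{lemma}\label{weak}
Let $C$ be weakly $f$-divisible, and let $L$ be an $f$-divisible $S$-submodule. If the $D$-submodules containing $L$ satisfy the descending chain condition, then $C$ is almost $f$-divisible.
\end{lemma}

\begin{proof}
Put $C_0=C$ and $C_{n+1}=\bigcap_kf^kC_n$. By induction, $C_n$ contains $L$ and $p^{nN}C$. For large $n$ we have $C_n=C_{n+1}$, and then $C_n=fC_n$.
\end{proof}

\section{A Frobenius criterion for divisibility}\label{criterion}

Here we reduce Theorem \ref{Kash} to the construction of an auxiliary module. We work in Setup \ref{setup}, and $f$ denotes a distinguished element. For a map $\beta\colon C\to\varphi^*C$, we write $\beta^n\colon C\to\varphi^{n*}C$ for its iterates.

\subsection{Torsion modules}

\begin{lemma}\label{key}
Let $C$ be a $p$-divisible, $f$-torsion $D$-module of finite corank, and let $\beta\colon C\to\varphi^*C$ be $D$-linear. For every $m$ there is an $n$ such that
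\[
\beta^n(C[p^m])\subseteq\varphi^{n*}(f^kC)\quad\text{for all }k.
\]
\end{lemma}

\begin{proof}
Write $\varphi^*C=\bigoplus x^\alpha\otimes C$, and let $\kappa\colon C\to C$ be $\beta$ followed by projection to the summand with $\alpha=(p-1,\dots,p-1)$. Then $\kappa(\varphi(s)c)=s\kappa(c)$, and for $S$-submodules $A,B\subseteq C$,
\begin{equation}\label{adj}
\beta^n(A)\subseteq\varphi^{n*}B\iff\kappa^n(A)\subseteq B.
\end{equation}

Since $C[p^m]$ has finite length, it is generated over $D$ by a finitely generated $S$-module $A_0$, and $\beta(A_0)\subseteq\varphi^*(D_{\le b}A_0)$ for some $b$. As $(x_i+X_i)^p-x_i^p\in(p,X_i^p)$, formula \eqref{taylor} shows that
\[
D_{\le a}\,\varphi^*B\subseteq\varphi^*(D_{\le m+a/p}B)
\]
for every $S$-submodule $B\subseteq C[p^m]$. Choose $a\ge b+m+a/p$. The finitely generated module $A=D_{\le a}A_0$ then satisfies $\kappa(A)\subseteq A$.

The chain $\kappa^n(A)$ stabilizes. For finitely generated modules killed by $p$, this is the Hartshorne--Speiser--Lyubeznik--Gabber theorem \cite[Proposition 2.14]{BB}. Stabilization passes to extensions, so we may apply that theorem to the modules $p^iA/p^{i+1}A$. Let $\kappa^{n_0}(A)$ be the stable value.

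Fix $k$, and choose a finitely generated $A'\subseteq C$ with $p^kA'=A$. For $n\gg0$ we have $f^{p^n}A'=0$, so $A=\varphi^n(f)^kA'$ by \eqref{phin}. Therefore
\[
\beta^n(A)\subseteq\varphi^n(f)^k\varphi^{n*}C=\varphi^{n*}(f^kC).
\]
By \eqref{adj}, $\kappa^{n_0}(A)=\kappa^n(A)\subseteq f^kC$. This holds for every $k$, so $\beta^{n_0}(A)$ lies in the $D$-module $\varphi^{n_0*}(\bigcap_kf^kC)$. Since $DA=C[p^m]$, the lemma follows.
\end{proof}

\begin{corollary}\label{vertical}
Suppose that $J$ contains $p$ and $f$, and choose $N$ such that $C=p^NH^j_J(S)$ is $p$-divisible. Then $C$ is $f$-divisible.
\end{corollary}

\begin{proof}
Apply Lemma \ref{key} to the isomorphism $\theta\colon C\to\varphi^*C$. It gives $\varphi^{n*}(C[p^m])\subseteq\varphi^{n*}(fC)$, so $C[p^m]\subseteq fC$ for every $m$.
\end{proof}

\subsection{Frobenius covers}

\begin{definition}
A \emph{Frobenius cover} of $M=H^j_J(S)$ is a $D$-linear map $\Lambda\to M$ that is surjective after inverting $p$, together with a $D$-linear map
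\[
\beta\colon\cA\to\varphi^*\cA,\qquad\text{where }\cA=\Lambda\otimes\QQ_p/\ZZ_p.
\]
We require the induced map $\rho\colon\cA\to T\subseteq\bT$ to satisfy $\theta\rho=\varphi^*(\rho)\beta$.
\end{definition}

\begin{proposition}\label{crit}
Let $\Lambda$ be a Frobenius cover of $M$, and let $L$ be its image in $M_\QQ$.
\begin{enumerate}
\item[(i)] We have $\theta(T)=\varphi^*T$.
\item[(ii)] Suppose that $f\in J$, that $\Lambda$ is $f$-torsion and weakly $f$-divisible, and that $M_\QQ/L$ has finite corank. Then $M$ is weakly $f$-divisible, and the cokernel of $p^a\Lambda\to M$ has finite corank for every $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $T=\rho(\cA)$, we have $\theta(T)\subseteq\varphi^*T$. The exact faithful functor $\varphi^*$ does not decrease the lengths of $T[p^m]$ and $\bT[p^m]/T[p^m]$. It preserves their sum, because $\theta$ is an isomorphism. So it preserves both, and the inclusion is an equality.

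(ii) By \eqref{les}, the $p$-torsion submodule of $M$ is a quotient of $H^j_{J+pS}(S)$. It therefore has finite corank, and it is weakly $f$-divisible by Corollary \ref{vertical}. Since $M_\QQ/p^aL\cong M_\QQ/L$, the assertion on cokernels follows. Let $M'$ be the image of $M$ in $M_\QQ$. Then $L$ is weakly $f$-divisible and $M'/L$ is a quotient of $K=\ker\rho$. It remains to prove that $K$ is weakly $f$-divisible.

We first reduce to the case in which $K$ has finite corank. Consider the $D$-submodule
\[
K_1=\{c\in K:\beta^n(c)\in\varphi^{n*}(f^kK)\text{ for all }n,k\ge0\}.
\]
It satisfies $\beta(K_1)\subseteq\varphi^*K_1$ and $K_1\subseteq\bigcap_kf^kK$. The kernel $K_0$ of $\cA\to M_\QQ/L$ is a quotient of $\ker(\Lambda_\QQ\to M_\QQ)$, so it is $\varphi^n(f)$-divisible for all $n$ by Lemma \ref{rational}. Hence
\[
\beta^n(K_0)\subseteq\varphi^n(f)^k\varphi^{n*}K=\varphi^{n*}(f^kK),
\]
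that is, $K_0\subseteq K_1$. Thus $K/K_1$ is a subquotient of $M_\QQ/L$. We replace $\cA$ and $K$ by their quotients by $K_1$. Now $K$ has finite corank, and we fix $N$ such that $p^NK$ is $p$-divisible.

Let $c\in K$ and $k\ge0$. We show that $p^Nc\in f^kK$. By Lemma \ref{rational}, $c=f^ka$ for some $a\in\cA$. The element $t=\rho(a)$ is killed by $f^k$ and by some $p^m$. Let $n$ be given by Lemma \ref{key} for the module $p^NK$ and this $m$. By (i), there is an $a'\in\cA$ with $\theta^n\rho(a')=1\otimes t$. Then $p^ma'\in K$, so $p^{m+N}a'\in p^NK=p^{m+N}K$. After changing $a'$ by an element of $K$, we have $p^{m+N}a'=0$.

The element $c'=\varphi^n(f)^ka'$ lies in $K$, and $p^Nc'\in(p^NK)[p^m]$. By the choice of $n$,
\[
\beta^n(p^Nc')\in\varphi^{n*}(f^kK).
\]
On the other hand, $\beta^n(a')-1\otimes a\in\varphi^{n*}K$, and multiplying by $\varphi^n(f)^k$ gives
\[
\beta^n(c')-1\otimes c\in\varphi^{n*}(f^kK).
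\]
So $1\otimes p^Nc\in\varphi^{n*}(f^kK)$, and $p^Nc\in f^kK$ by faithful flatness.
\end{proof}

\section{The construction of Frobenius covers}\label{covers}

This section is devoted to the following theorem, which is proved in the last subsection. Its hypothesis on $\xi$ will later be arranged by adding a variable.

\begin{theorem}\label{exist}
Let $S$ be algebraic, and let $J=J_0S$, where $J_0\subseteq S_0$ contains $\xi=p-u^2$ for $u=x_d$. Then $H^j_J(S)$ has a Frobenius cover that is $f$-torsion and $f$-divisible for every distinguished $f\in J$.
\end{theorem}

\subsection{Regular strata}

We may assume that $S_0$ is a domain. Apply de Jong's theorem on semistable alterations \cite[Theorem 6.5]{dJ} to the blowup of $J_0$. We obtain a regular integral scheme $X\subseteq P=\PP^e_{S_0}$, closed in $P$ and generically finite and surjective over $\Spec S_0$, with the following property. If $Y_1,\dots,Y_r$ are the components of the preimage of $\mathbb V(J_0)$ that are flat over $W$, then every intersection of some of the $Y_i$ is regular and flat over $W$. We call these intersections \emph{strata}.

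Let $Y$ be a stratum, with ideal $\cJ\subseteq\mathcal O_P$, and let $\cN$ be its normal bundle in $\mathbb V(\xi)\subseteq P$. On a standard chart of $P$, we use the coordinates $t$ over $W$ consisting of $x$ and the affine coordinates of $\PP^e$.

\begin{lemma}\label{rank}
Near a closed point of $Y$ of characteristic $p$, the ideal $\cJ$ is generated by a regular sequence $\xi,z_1,\dots,z_c$, and the matrix $(\partial z_l/\partial t_i)$ has rank $c$ on $Y$. After inverting $p$, it still has rank $c$ when the derivatives with respect to $u$ are omitted.
\end{lemma}

\begin{proof}
Let $\mathfrak n$ be the maximal ideal of the point in $P$. Since $u\in\mathfrak n$, we have $\xi\equiv p$ modulo $\mathfrak n^2$. As $Y$ is regular, $\cJ$ is generated by part of a regular system of parameters, which we may take to begin with $\xi$. The remaining elements $z_l$ are then independent in $\mathfrak n/(p,\mathfrak n^2)$, which is the first assertion. The second holds because the generic fiber of $Y$ is smooth over the field $W_\QQ[u]/(\xi)$.
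\end{proof}

Cover the special fiber of $P$ by finitely many affine opens, each inside a standard chart, on which every stratum is empty or has such generators. Below, $U$ is an intersection of members of this cover, $A$ is the $(p,u)$-adic completion of $\mathcal O(U)$, and $O=A/\cJ A$. The ring $O$ has no $p$-torsion. Raising the homogeneous coordinates to the $p$-th power extends $\varphi$ to every $A$, and $(A,(\xi))$ is a bounded prism in the sense of \cite{BS}.

Suppose that $\mathcal F$ assigns a module to each pair $(Y,U)$, compatibly with restriction. We write $\Cech_Y(\mathcal F)$ for the alternating \v Cech complex in $U$, and $\Cech(\mathcal F)$ for the total alternating \v Cech complex in $Y$ and $U$. The latter is a finite iterated extension of shifts of the former.

\subsection{Prismatic envelopes}

Let $\Delta_Y=A\{z/\xi\}^\wedge$ be the prismatic envelope of $\cJ$. It is the universal prism over $A$ in which $\cJ$ maps into $(\xi)$. By \cite[Proposition 3.13]{BS}, it is $(p,\xi)$-completely flat over $W[[u]]$, so $\xi,p$ is a regular sequence on it. Put $w_l=z_l/\xi$ and $B=\Delta_Y/\xi\Delta_Y$. The next description is known (cf.\ \cite{BL2}), and we include its short proof.

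\begin{lemma}\label{PD}
After a $p$-completely faithfully flat extension of $O$, the ring $B$ becomes the $p$-completed divided power polynomial algebra on $w-w^0$, for some constants $w^0$. Consequently:
\begin{enumerate}
\item[(i)] $B$ is the $p$-adic completion of a subring $B^\circ=\bigcup_nB_{\le n}$, where $B_{\le n}/B_{\le n-1}$ is the divided power $\Gamma^n(\cN^\vee)$, and $B^\circ_\QQ=O_\QQ[w]$ is filtered by degree.
\item[(ii)] The derivations $\partial/\partial w_l$ act on $B^\circ$ and on $B$, and both Koszul complexes are resolutions of $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C$ be an $O$-algebra in which $p$ is nilpotent. The Witt vector functor $\mathbb W$ is right adjoint to the forgetful functor on $\delta$-rings. Hence maps $B\to C$ over $O$ correspond to solutions $w\in\mathbb W(C)^c$ of $\xi w=z$, where $A$ acts through its $\delta$-map to $\mathbb W(C)$.

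In $\mathbb W(C)$ we have $\xi=V(v)$ and $z=V(z')$, and $v$ is a unit because $\delta(\xi)$ is. The equation becomes $F(w)=z'/v$. The map $F\colon\mathbb W\to\mathbb W$ is faithfully flat, and the zeroth coordinate identifies its kernel with the divided power hull $\mathbb G_a^\sharp$ \cite[Section 3.4]{BL}. So $B/p^mB$ is the coordinate ring of a $(\mathbb G_a^\sharp)^c$-torsor, compatibly in $m$. This proves the first assertion.

Translations preserve the degree filtration on a divided power algebra, act trivially on its graded pieces, and commute with the derivatives. Thus (i) and the action in (ii) follow by descent. The Koszul complex of $B^\circ$ is filtered by the complexes $\Gamma^{n-\bullet}\otimes\wedge^\bullet$, which are exact for $n>0$. Exactness is preserved by completion, as the terms have no $p$-torsion.
\end{proof}

\subsection{A Noetherian ring of operators}

Let $A^{(1)}=A[X]\{X/\xi\}^\wedge$, where there is one variable $X_i$ for each $t_i$, and $\varphi(t_i+X_i)=(t_i+X_i)^p$. Taylor expansion gives a $\delta$-map $\varepsilon\colon A\to A^{(1)}$ with $\varepsilon(t)=t+X$. Maps from $A^{(1)}$ to a prism over $A$ classify the $\delta$-maps of $W$-algebras from $A$ that agree with the structure map modulo $\xi$. So $A^{(1)}$ is independent of the chart, and has the comultiplication $X\mapsto X\otimes1+1\otimes X$. As for ordinary differential operators, this makes
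\[
\cD(U)=\Hom_A(A^{(1)},A)
\]
a ring. By the universal property of $\Delta_Y$, the map $\varepsilon$ extends to $\Delta_Y\to\Delta_Y\widehat\otimes_AA^{(1)}$. We let $\psi\in\cD(U)$ act on $A$ and on $\Delta_Y$ by $(1\otimes\psi)\varepsilon$. These actions commute with restriction in $U$ and $Y$. They preserve $\cJ^n$ and $\xi^n\Delta_Y$, because $\xi$ divides $X$.

Since $(X)$ is a $\delta$-ideal, the torsor in the proof of Lemma \ref{PD} is trivial for $A^{(1)}$. Thus $A^{(1)}/\xi$ is the completed divided power algebra over $A/\xi$ on $y=X/\xi$, and $A^{(1)}$ is the completion of a free $A$-module. Writing $\cT$ for the tangent bundle of $P$ over $W$, we get
\[
\cD/\xi\cD=\prod_{n\ge0}\Sym^n\cT\otimes A/\xi.
\]
The element $\eta=\varepsilon(\xi)/\xi$ is a unit. Modulo $\xi$ we have
\begin{equation}\label{coaction}
\eta=1-2uy_u,\qquad\varepsilon(w_l)=\eta^{-1}\Big(w_l+\sum_i\frac{\partial z_l}{\partial t_i}\,y_i\Big),
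\end{equation}
and the comultiplication is $y\mapsto y\otimes1+\eta\otimes y$.

Let $\bD$ be the ring of global sections of $\cD$. We have $\psi\xi=\xi\sigma(\psi)$, where $\sigma$ is the automorphism $\psi\mapsto\psi(\eta\,\cdot)$. So $\cU=\bD/\xi\bD$ is a ring, and $S/\xi S$ is central in it. By the Euler sequence, the bundles $\Sym^n\cT$ have no higher cohomology, and their global sections form an algebra generated in degree one. Therefore
\[
\cU=\prod_{n\ge0}\Gamma(P,\Sym^n\cT)\otimes_{S_0}S/\xi S.
\]

Let $\tau_1,\dots,\tau_s$ be the vector fields $\partial/\partial x_i$ for $i<d$, together with generators of the global vector fields on $\PP^e_W$. Put $\vartheta=\partial/\partial u$. We regard these as elements of $\cU$ in the factor $n=1$. Modulo $u$ the comultiplication is additive, so $\cU/u\cU$ is a quotient of a commutative power series ring in $\tau,\vartheta$ over $S/(p,u)$. Since $\cU$ is $u$-adically complete, it is Noetherian, and its elements are convergent series in $\tau$ and $\vartheta$.

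The comultiplication also shows that the $\tau_i$ commute and that $\vartheta\tau_i=\tau_i(\vartheta-2u)$. As $\sigma(\tau_i)=\tau_i$ and $\sigma(\vartheta)=\vartheta-2u$, we conclude that
\begin{equation}\label{normal}
\psi\tau_i=\tau_i\sigma(\psi)\quad\text{for all }\psi\in\cU.
\end{equation}

For a left or right $\cU$-module $G$, let $G\{k\}$ denote $G$ with $\cU$ acting through $\sigma^k$. Then $\xi^k\Delta_Y/\xi^{k+1}\Delta_Y=B\{k\}$. By \eqref{coaction}, a vector field $a$ acts on $B\{k\}$ as the $O$-linear operator
\begin{equation}\label{action}
\sum_la(z_l)\frac{\partial}{\partial w_l}+a(\xi)\Big(k-\sum_lw_l\frac{\partial}{\partial w_l}\Big).
\end{equation}
Here $\tau_i(\xi)=0$ and $\vartheta(\xi)=-2u$.

\begin{remark}[Duals]
For a bounded complex $C$ of $S$-modules, put $C^*=\Hom_S(C,I^\bullet)$, where $I^\bullet$ is the Cousin complex of $S$. Thus $C^*$ represents $\RHom_S(C,S)$. After transposing operators, $I^\bullet$ is a complex of right $D$-modules, and $C^*=\Hom_D(C\otimes_SD,I^\bullet)$. So $C^*$ is functorial for differential operators (cf.\ \cite{Sai}).

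An element $\psi\in\bD$ acts on $\Delta_Y/\xi^n$ and on $A/\cJ^n$ as a differential operator over $S$. The corresponding $D$-linear map is
\[
b\otimes1\mapsto\sum_{|\alpha|<n}(1\otimes\psi)\big(X^\alpha\varepsilon(b)\big)\otimes\partial^{[\alpha]},
\]
where $\alpha$ involves only the coordinates $x$. The duals of the \v Cech complexes below are therefore complexes of right $\bD$-modules.
\end{remark}

\begin{proposition}\label{coherent}
For each stratum $Y$, the cohomology of $\Cech_Y(B)^*$ is finitely generated over $\cU$.
\end{proposition}

\begin{proof}
These cohomology modules are derived $u$-complete, because $S$ is $p$-complete and $u^2$ acts as $p$. Their reductions modulo $u$ embed in the cohomology of $K=\Cech_Y(B/uB)^*$. By Nakayama's lemma for derived complete modules, it suffices to treat $K$.

The annihilators of the $B_{\le n}$ form a complete decreasing filtration of $K$. Modulo $u$, the coaction \eqref{coaction} is a translation. Hence $\Sym^m\cT$ lowers the filtration of $B/uB$ by $m$, and acts on the graded pieces by contraction through the map $\cT\to\cN/u\cN$. This map is surjective by Lemma \ref{rank}.

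Let $\bar Y=Y\cap\mathbb V(u)$, and let $\omega$ be the relative dualizing complex of $\bar Y$ over $S$. By Grothendieck duality, the cohomology of $\operatorname{gr}K$ is
\[
\bigoplus_{n\ge0}H^*(\bar Y,\Sym^n\cN\otimes\omega).
\]
Since $\tau,\vartheta$ generate $\cN$ on the proper $S$-scheme $\bar Y$, this is finitely generated over the polynomial ring in $\tau,\vartheta$ over $S/(p,u)$. The boundaries in the spectral sequence of $K$ are submodules, so it degenerates at a finite page. It follows that $H^*(K)$ is complete for a filtration whose graded module is finitely generated. Hence $H^*(K)$ is finitely generated.
\end{proof}

\subsection{Weights}

Put $\Delta=\Cech(\Delta_Y)$ and $C_n=\Cech(A/\cJ^n)$. We compare the duals of $\Delta/\xi^n$ and $C_n$ using the eigenvalues of $\vartheta$.

A right $\bD$-module is \emph{pure of weight $k$} if it is killed by $\xi$, by all $\tau_i$, and by $\vartheta+2uk$. It is \emph{negative} if each subquotient that is pure of some weight $k\ge0$ is $p$-torsion. Negative modules are closed under subquotients and extensions. The twist $\{-1\}$ lowers weights by one, so it preserves negativity. A $\cU$-module killed by a power of
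\[
b_m=p^m\prod_{i=1}^m(\vartheta-2ui)
\]
is negative, since in weight $k\ge0$ this operator is a scalar dividing a power of $p$.

\begin{lemma}\label{AR}
Let $G$ be a finitely generated right $\cU$-module, and let $\tau=\tau_i$. If $G/G\tau$ is negative, then so is $G$.
\end{lemma}

\begin{proof}
Let $G_0$ be a pure subquotient of nonnegative weight. After passing to a quotient of $G$, we may assume that $G_0$ is an essential submodule. By \eqref{normal}, the kernel and image of $\tau^n$ are submodules. The kernels stabilize, so $G\tau^n$ meets the kernel of $\tau$ trivially for $n\gg0$. That kernel contains $G_0$, so $G\tau^n=0$. Each $G\tau^m/G\tau^{m+1}$ is a quotient of $(G/G\tau)\{-m\}$, hence negative. Therefore $G_0$ is $p$-torsion.
\end{proof}

\begin{proposition}\label{lift}
The maps $H^j((\Delta/\xi^n)^*)\to H^j(C_n^*)$ are surjective after inverting $p$.
\end{proposition}

\begin{proof}
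The map $A\to\Delta_Y$ identifies $\cJ^k/\cJ^{k+1}$ with the submodule $O[w]_{\le k}\subseteq B\{k\}$ of polynomials of degree at most $k$. Hence $C_n\to\Delta/\xi^n$ is injective, and its cokernel is filtered by shifts of the complexes $\Cech_Y(Q_k)$, where
\[
Q_k=B\{k\}/O[w]_{\le k},\qquad0\le k<n.
\]
Filter $O[w]_{\le k}$ by degree. By \eqref{action}, the $\tau_i$ kill the piece of degree $m$, and $\vartheta$ acts on it as $-2u(k-m)$. So $H^j(C_n^*)$ has a finite filtration by pure modules of nonnegative weight. We will show that $\Cech_Y(Q_k)^*$ has negative cohomology. The connecting map out of $H^j(C_n^*)$ then has $p$-torsion image, which proves the proposition.

By \eqref{normal}, the Koszul complex $\Kos(\tau;Q_k)$ is a complex of $\cU$-modules, whose $i$-th term is a sum of copies of $Q_k\{-i\}$. We claim that, on each $U$, some $b_m$ kills its cohomology.

Write $\partial$ for the sequence of operators $\partial/\partial w_l$. By \eqref{action}, each $\tau_i$ is an $O$-linear combination of these. By Lemma \ref{rank}, there is an $a$ such that each $p^a\partial/\partial w_l$ is an $O$-linear combination of the $\tau_i$. Let $Z$ be $B^\circ$ or $B/B^\circ$. Then $\Kos(\tau;Z)$ is a direct summand of $\Kos(\tau,p^a\partial;Z)$, while $\Kos(\tau,\partial;Z)$ is a sum of shifts of $\Kos(\partial;Z)$. So multiplication by $p^{ac}$ on $\Kos(\tau;Z)$ factors through a finite sum of shifts of $\Kos(\partial;Z)$.

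Now apply Lemma \ref{PD}(ii). Since $p$ is invertible on $B/B^\circ$, the complex $\Kos(\tau;B/B^\circ)$ is exact. Also, $p^{ac}H^*(\Kos(\tau;B^\circ))$ is finitely generated over $O$. Thus $H^*(\Kos(\tau;Q_k))$ can be computed with $B^\circ$ in place of $B$, and its multiple by $p^{ac}$ is finitely generated over $O$.

The module $B_{\le k}/O[w]_{\le k}$ is $p$-torsion. In the $i$-th Koszul term, $\vartheta$ acts on the piece of degree $l>k$ as $2u(l+i-k)$. So each cohomology class is killed by some $b_m$. These operators are $O$-linear, and the claim follows from finite generation.

It follows that a power of some $b_m$ kills the cohomology of $K_s$, where
\[
K_i=\Cech_Y(\Kos(\tau_1,\dots,\tau_i;Q_k))^*.
\]
By Proposition \ref{coherent}, every $H^*(K_i)$ is finitely generated over $\cU$. Moreover, $H^*(K_{i-1})/H^*(K_{i-1})\tau_i$ embeds in $H^*(K_i)$. Lemma \ref{AR} and descending induction show that $H^*(K_0)$ is negative.
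\end{proof}

\subsection{The existence of Frobenius covers}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $\widehat S$ be the $\xi$-adic completion of $S$, and put
\[
\Omega=\RHom_S(\Delta,\widehat S),\qquad H=H^{j-1}(\Omega),\qquad G=H^j(R\Gamma_\xi\Omega)=\varinjlim H^j((\Delta/\xi^n)^*).
\]
The unit $S\to\Delta$ gives a map $\Omega\to\widehat S$. Since $J^n$ kills $\Delta/\xi^n$, we have $R\Gamma_\xi\Omega=R\Gamma_J\Omega$. We thus obtain maps
\[
H^1_\xi(H)\hookrightarrow G\to H^j_J(\widehat S)=M.
\]
Let $\Lambda=D\otimes_SH^1_\xi(H)$, with the induced $D$-linear map to $M$. We check the required properties in turn.

\emph{Divisibility.} Let $f\in J$ be distinguished. In each $\Delta_Y$ the element $f/\xi$ is a unit, by \cite[Lemma 2.24]{BS}. So $f$ acts on $\Delta$, and hence on $H$, as $\xi$ times an $S$-linear automorphism. Therefore $H^1_\xi(H)$ is $f$-torsion and $f$-divisible. The same holds for $\Lambda$, because the graded pieces of its order filtration are sums of copies of $H^1_\xi(H)$.

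\emph{Frobenius.} The Frobenius maps of the envelopes give $\varphi^*\Delta\to\Delta$. Dually, we get $\Omega\to\varphi^*\Omega$, compatible with the maps to $\widehat S=\varphi^*\widehat S$. This induces a map from
\[
H^1_\xi(H)\otimes\QQ_p/\ZZ_p=H^2_{(p,\xi)}(H)
\]
to its pullback by $\varphi$, and we extend it $D$-linearly to $\beta$. Up to sign, the restriction of $\rho$ to this module is the natural composite
\[
H^2_{(p,\xi)}(H)\to H^{j+1}_{(p,\xi)}(\Omega)=H^{j+1}_{J+pS}(\Omega)\to H^{j+1}_{J+pS}(\widehat S)=\bT.
\]
Hence $\theta\rho=\varphi^*(\rho)\beta$.

\emph{Surjectivity of $G_\QQ\to M_\QQ$.} By Proposition \ref{lift}, it suffices to treat $\varinjlim C_n^*\to R\Gamma_J(S)$. By duality and Mayer--Vietoris, this is the base change to $S$ of the trace map
\[
R\Gamma_{Y_1\cup\dots\cup Y_r}(P,\omega_{P/S_0})[e]\to R\Gamma_{J_0}(S_0).
\]
The Jacobian section of $\omega_{X/S_0}$ and the trace give maps
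\[
S_0\to R\Gamma(X,\omega_{X/S_0})\to R\Gamma_X(P,\omega_{P/S_0})[e]\to S_0.
\]
Their composite is the degree of $X$ over $S_0$, as one checks at the generic point. Apply $R\Gamma_{J_0}$ and invert $p$. The preimage of $\mathbb V(J_0)$ in $X$ becomes $Y_1\cup\dots\cup Y_r$, so the first trace map acquires a section.

\emph{Surjectivity of $\Lambda_\QQ\to M_\QQ$.} The sequence $0\to\xi\Delta\to\Delta\to\Delta/\xi\to0$ embeds a twist of $G/\xi G$ in $H^{j+1}((\Delta/\xi)^*)$. So $G/\xi G$ is a Noetherian $\cU$-module by Proposition \ref{coherent}. It is the union of the images of the $\bD$-submodules $G[\xi^n]$. Hence $G=G[\xi^n]+\xi G$ for some $n$, and then $\xi^nG$ is $\xi$-divisible.

The quotient $G/H^1_\xi(H)$ embeds in $H^j(\Omega)$. That module is derived $\xi$-complete, so it has no nonzero $\xi$-divisible submodule. Thus $\xi^nG\subseteq H^1_\xi(H)$. The image of $\Lambda_\QQ$ therefore contains $\xi^nM_\QQ$, which equals $M_\QQ$ by Lemma \ref{rational}.
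\end{proof}

\section{Kashiwara's theorem up to isogeny}\label{kashiwara}

We now prove Theorems \ref{Kash} and \ref{Fmod}. We apply Proposition \ref{crit} twice, first to algebraic ideals and then to arbitrary ideals of a power series ring.

\subsection{Algebraic ideals}

\begin{lemma}\label{Bernstein}
Let $S$ and $J=J_0S$ be algebraic. If $L\subseteq M_\QQ$ is a $D$-submodule with $L_\QQ=M_\QQ$, then $M_\QQ/L$ has finite corank.
\end{lemma}

\begin{proof}
Local cohomology and direct images preserve holonomicity in characteristic zero. So $V=H^j_{J_0}(S_0)_\QQ$ is holonomic over the Weyl algebra of $W_\QQ[x]$. Choose a filtration $V_n$, compatible with the Bernstein filtration, with $\dim V_n=O(n^d)$. Let $L_0\subseteq V$ be the span over $\bigoplus S_0\partial^{[\alpha]}$ of a finite set of generators of $V$.

The images of the $L_0\cap V_n$ in $L_0/pL_0$ have $\kk$-dimension at most $\dim V_n$. They form an exhaustive filtration compatible with the Bernstein filtration on the differential operators of $\kk[x]$. A module with such a filtration has finite length \cite{Bav,Lyu11}. So $V/L_0$ has finite corank. Being $p$-torsion, it equals $M_\QQ/SL_0$. Finally, $L$ contains $p^aSL_0$ for some $a$.
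\end{proof}

\begin{theorem}\label{algebraic}
Let $S$ and $J$ be algebraic. Then $\theta(T)=\varphi^*T$, and $M$ is almost $f$-divisible for every distinguished $f\in J$.
\end{theorem}

\begin{proof}
If $J_0$ contains $p-x_d^2$, combine Theorem \ref{exist}, Lemma \ref{Bernstein}, Proposition \ref{crit}, and Lemma \ref{weak}.

In general, let $S'$ be the $p$-adic completion of $S[u]$, and put $J'=JS'+(p-u^2)S'$. Then
\[
H^{j+1}_{J'}(S')=M\otimes_WH^1_{p-u^2}(W[u]).
\]
The second factor is free over $W$. So $M$ is a quotient of this module as a $D$-module over $S$, and it is almost $f$-divisible. The inclusion $T'\subseteq\bT'$ for $J'$ is obtained from $T\subseteq\bT$ by tensoring with the free module $H^1_u(W[u])$, compatibly with $\theta$. This gives the assertion on $T$.
\end{proof}

\subsection{Power series rings}

Let $S=W_0[[x_1,\dots,x_d]]$, where $W_0$ is a Cohen ring with arbitrary residue field, and define $D$ by the same formula as before. Let $S'=W[[x]]$ be the faithfully flat extension obtained by passing to the perfect closure of the residue field. We write $M'$, $T'$, and $\bT'$ for the modules attached to $JS'$.

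\begin{theorem}\label{complete}
For every ideal $J$ of $S$, we have $\theta(T')=\varphi^*T'$. If $0\ne f\in J$ and $S/fS$ is regular, then $M=H^j_J(S)$ is almost $f$-divisible.
\end{theorem}

\begin{proof}
We may assume that $J$ is proper. If $f\notin(p)+\m^2$, we may take $f$ as a variable. Then $M$ is a module of inverse polynomials in $f$, which is $f$-divisible. So, when $f$ is given, we may assume after scaling by a unit that $f\in p+\m^2$.

The module $M'_\QQ$ is finitely generated over $D_\QQ$ \cite{MN,Lyu00}, and we may choose the generators in $M_\QQ$. The map $\ZZ_p\to S$ is regular, so $S$ is a filtered colimit of smooth $\ZZ_p$-algebras by Popescu's theorem \cite{Pop}. Hence there are a smooth $\ZZ_p$-algebra $S_0$ mapping to $S$, and an ideal $J_0$ with $J_0S=J$, such that these generators come from $H^j_{J_0}(S_0)_\QQ$.

Let $\m_0$ be the contraction of $\m$. We may also assume that $f$ comes from some $f_0\in J_0\cap(p+\m_0^2)$. After inverting an element outside $\m_0$, the ring $S_0$ is \'etale over a polynomial ring, and $f_0$ is distinguished in its $p$-adic completion $\tilde S$. Let $h$ be the composite $\tilde S\to S\to S'$, and let $\tilde M$ and $\tilde T$ be attached to $J_0\tilde S$.

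We claim that $\Lambda=h^*\tilde M\to M'$ is a Frobenius cover. It is $D$-linear, and it is surjective after inverting $p$ by the choice of $S_0$. We have $\Lambda\otimes\QQ_p/\ZZ_p=h^*\tilde T$. Since $h\varphi\equiv\varphi h$ modulo $p$, Theorem \ref{algebraic} and Remark \ref{pullback} give
\[
\beta\colon h^*\tilde T\cong h^*\varphi^*\tilde T\cong\varphi^*h^*\tilde T.
\]
To see that $\beta$ is compatible with $\theta$ on $\bT'$, apply the last sentence of Remark \ref{pullback} to the \v Cech complex of $\tilde S\otimes\QQ_p/\ZZ_p$ on generators of $J_0$. This proves the claim, and Proposition \ref{crit}(i) gives the first assertion.

The module $\tilde T[p]$ is an $F$-submodule of an $F$-finite module. So $h^*(\tilde T[p])$ is $F$-finite, and has finite length over $D$. It surjects onto $(h^*\tilde T)[p]$, because $\tilde T$ is $p$-divisible. Thus $h^*\tilde T$ has finite corank, and so does its quotient, the cokernel of $\Lambda\to M'_\QQ$.

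By Theorem \ref{algebraic}, $\tilde M$ has an $f_0$-divisible $D$-submodule $\tilde M_0$ containing some $p^a\tilde M$. In particular, $\Lambda$ is weakly $f$-divisible. By Proposition \ref{crit}(ii), so is $M'$, and hence so is $M$ by faithful flatness. Let $L$ be the image of $S\otimes\tilde M_0$ in $M$. It is $f$-divisible, and $M'/S'L$ has finite corank by the same proposition. By faithful flatness, the $D$-submodules of $M$ containing $L$ satisfy the descending chain condition. The proof of Lemma \ref{weak} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Fmod}]
Being an $F$-submodule can be checked locally and after a faithfully flat extension. So we may assume that $S=W[[x]]$ with $\kk$ perfect. The connecting map $H^j_J(S/pS)\to H^{j+1}_J(S)$ factors through $\bT[p]$. By \eqref{les}, its kernel is the preimage of $T[p]$, which is an $F$-submodule by Theorem \ref{complete}. This kernel is the image of $H^j_J(S)$, and the corresponding quotient is $H^{j+1}_J(S)[p]$. Both are $F$-finite by Remark \ref{Ffacts}.
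\end{proof}

\section{Affirmative answers up to bounded torsion}

In this section we deduce Theorems \ref{Main} and \ref{Ass}.

\subsection{Complete regular local rings}

Let $R$ be a complete regular local ring of mixed characteristic $p$. Write $R=S/fS$ with $S=W_0[[x]]$, and let $J$ be the preimage of an ideal $I$ of $R$.

\begin{theorem}[cf.\ Theorem \ref{Main}]\label{good}
The module $H^j_I(R)$ is isogenous to an $R$-module $G$ satisfying \eqref{F1}, \eqref{F2}, and \eqref{F3}.
\end{theorem}

\begin{proof}
Put $M=H^{j+1}_J(S)$. By Theorem \ref{complete}, it has an $f$-divisible $D$-submodule $M_0$ containing some $p^NM$. After extension to $S'$, the $p$-torsion submodule of $M_0$ has finite corank, by \eqref{les}. So for $n\gg0$, the $p$-torsion submodule $M_t$ of $M_1=p^nM_0$ is $p$-divisible. Let $G=M_1[f]$.

The inclusion $G\subseteq M[f]$ is an isogeny. So is $H^j_I(R)\to M[f]$, by \eqref{basic} and Theorem \ref{complete}. Since $G\subseteq M$, property \eqref{F1} follows from \cite{Lyu00}.

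Properties \eqref{F2} and \eqref{F3} descend along $R\to S'/fS'$, so we may assume that the residue field is perfect. We must show that the Bass numbers of $G$ at a prime $\p$ are finite, and vanish in degrees above $\dim\Supp G$. If $p\notin\p$, then $G_\p=H^j_I(R_\p)$, and this is proved in \cite{Lyu93}.

Suppose that $p\in\p$. Localize at $\p$, and let $\kappa$ be the residue field. Since $M_1$ is $f$-divisible and $f$-torsion, we have
\[
\Ext^i_R(\kappa,G)=\Ext^i_S(\kappa,M_1)\quad\text{and}\quad\Supp G=\Supp M_1.
\]
Put $M_2=M_1/M_t$. As $p$ is surjective on $M_t$ and injective on $M_2$,
\[
\Ext^i_S(\kappa,M_t)=\Ext^i_{S/p}(\kappa,M_t[p]),\qquad
\Ext^i_S(\kappa,M_2)=\Ext^{i-1}_{S/p}(\kappa,M_2/pM_2).
\]
Before localization, $M_t[p]$ is a $D$-subquotient of $H^j_J(S/pS)$. Likewise, $M_2/pM_2$ is a subquotient of some $M/p^aM$, so it has a finite filtration by $D$-subquotients of $H^{j+1}_J(S/pS)$. By Remark \ref{Ffacts}, both Ext groups are finite dimensional.

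The first group vanishes for $i>\dim\Supp M_t$, and the second for $i>1+\dim\Supp(M_2/pM_2)$. No minimal prime of $M_2$ contains $p$, so the latter bound is at most $\dim\Supp M_2$. The long exact sequence of Ext completes the proof.
\end{proof}

\begin{theorem}[cf.\ Theorem \ref{Main}]\label{iterated}
Let $E_R$ be the injective hull of the residue field of $R$. Then $H^i_\m H^j_I(R)$ is isogenous to $E_R^{\,r}$, for an integer $r$ that depends only on $R/I$, $i$, and $\dim R-j$.
\end{theorem}

\begin{proof}
Keep the notation of the previous proof, over the original ring $S$. The module $H^i_\m(M)$ is Artinian \cite{Lyu00}, so $p^aH^i_\m(M)$ is $p$-divisible for $a\gg0$. A $p$-divisible Artinian $D$-module is injective over $S$ \cite[Lemma 4.2]{NW}. Hence $H^i_\m(M)$ and $H^i_\m(M_1)$ are isogenous to $E_S^{\,r}$ for some $r$, and similarly in degree $i-1$. The exact sequence
\[
0\to H^{i-1}_\m(M_1)/fH^{i-1}_\m(M_1)\to H^i_\m(G)\to H^i_\m(M_1)[f]\to0
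\]
shows that $H^i_\m(G)$ is isogenous to $E_S^{\,r}[f]=E_R^{\,r}$.

The integer $r$ is the rank of the Matlis dual of $H^i_\m H^{j+1}_J(S)$. It is unchanged when $(S,J,j)$ is replaced by $(S[[y]],J+(y),j+1)$, since this tensors the module with the inverse polynomials in $y$. By formal smoothness, any two complete unramified presentations of $R/I$ become isomorphic after finitely many such steps on each side. This proves the independence.
\end{proof}

\subsection{Associated primes}

\begin{proof}[Proof of Theorem \ref{Ass}]
Suppose first that $R$ is local. If it contains a field, take $Q=0$ \cite{HS,Lyu93}. Otherwise, Theorem \ref{good} gives an isogeny $H^j_I(\widehat R)\to G$. Let $Q$ be the kernel of its restriction to $H^j_I(R)$. The associated primes of the quotient are contractions of associated primes of $G$.

Now let $R$ be finitely generated over $\ZZ$. The assertion can be checked on a finite affine cover, by intersecting the preimages of the submodules $Q$. So we work near a maximal ideal $\m$, of residue characteristic $p$. If $R$ has characteristic $p$ or is smooth over $\ZZ$ near $\m$, take $Q=0$ \cite{HS,BBLSZ}.

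In the remaining case $R_\m$ is ramified. A regular system of parameters defines a map $\ZZ[x]\to R$ that is unramified at $\m$. After localizing, we may therefore assume that $R=S_0/fS_0$, with $S_0$ \'etale over $\ZZ[x]$ and $f\in p+\m^2$. We may also assume that $f$ is distinguished in the $p$-adic completion $S$, and that $R[1/p]$ is smooth over $\ZZ$.

Consider the sequence \eqref{basic} for $S_0$, and let $Q$ be the $p$-torsion submodule of its first term. Then $Q=Q\otimes S$ is killed by a power of $p$, by Theorem \ref{algebraic}. An associated prime of $H^j_I(R)/Q$ that contains $p$ is associated to $H^{j+1}_J(S_0)$. Any other is associated to $H^j_I(R[1/p])$. Both sets are finite by \cite{BBLSZ}.
\end{proof}

\section{Lyubeznik numbers as the obstruction to finiteness}

We finish with the proof of Theorem \ref{Numbers}. The implication from (iv) to (ii) below adapts the construction of Ma \cite{Ma}.

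\begin{theorem}[cf.\ Theorem \ref{Numbers}]\label{agreement}
Let $A=S/J$, where $S=W_0[[x]]$ and $p\in J$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\lambda_{i,j}(A_\p)=\newLyu_{i,j}(A_\p)$ for all $i,j$ and all primes $\p$.
\item[(ii)] Every $H^j_J(S)$ is $p$-divisible.
\item[(iii)] If $R$ is a complete regular local ring and $R/I\cong A[[y_1,\dots,y_n]]$ for some $n\ge0$, then every $H^j_I(R)$ satisfies \eqref{F1}, \eqref{F2}, and \eqref{F3}.
\item[(iv)] If $R$ is a complete regular local ring and $R/I\cong A[[y_1,y_2]]$, then every $H^j_I(R)$ has finite Bass numbers.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $M^j=H^j_J(S)$. There are exact sequences of $F$-modules
\begin{equation}\label{modp}
0\to M^j/pM^j\to H^j_J(S/pS)\to M^{j+1}[p]\to0.
\end{equation}
If (ii) holds, then $\RHom_S(S/pS,M^{j+1})=H^j_J(S/pS)$. So $M^{j+1}$ over $S$ and $H^j_J(S/pS)$ over $S/pS$ have the same Bass numbers at every prime, which is (i).

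If (ii) fails, choose $j$ with $M^j/pM^j\ne0$, and let $\p$ be minimal in its support. Then $(M^j/pM^j)_\p$ is injective over $S_\p/pS_\p$ by Remark \ref{Ffacts}, so \eqref{modp} splits at $\p$. Comparing socles gives $\lambda_{0,l}(A_\p)>\newLyu_{0,l}(A_\p)$ for $l=\dim S_\p-j-1$. Thus (i) and (ii) are equivalent. In particular, (ii) does not depend on the presentation of $A$. It passes to power series rings over $A$ by flat base change.

Assume (ii), and let $R$ be as in (iii). If $R$ contains a field, we apply \cite{HS}. Otherwise write $R=S_1/fS_1$ with $S_1$ unramified, and let $J_1$ be the preimage of $I$. The modules $H^j_{J_1}(S_1)$ are $p$-divisible. They are then $f$-divisible: this is clear if $f$ is a variable, and otherwise follows from Corollary \ref{vertical} after extending the residue field. So $H^j_I(R)=H^{j+1}_{J_1}(S_1)[f]$, and we may take $M_1=M$ in the proof of Theorem \ref{good}. Then $G=H^j_I(R)$, which proves (iii). Clearly (iii) implies (iv).

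Finally, suppose that (ii) fails, and take $j$ and $\p$ as above. Put
\[
S_1=S[[y_1,y_2,z_1,z_2]],\qquad J_1=JS_1+(z_1,z_2),\qquad f=p+y_1z_1+y_2z_2.
\]
The ring $R=S_1/fS_1$ is regular, and $R/J_1R=A[[y_1,y_2]]$. Let $Q$ be the cokernel of $f$ on $H^{j+2}_{J_1}(S_1)$. It is a submodule of $H^{j+2}_{J_1}(R)$, and it is killed by a power of $p$ by Theorem \ref{complete}. Moreover,
\[
Q/pQ=(M^j/pM^j)\otimes_{\FF_p}H^2_{(z_1,z_2)}\big(\FF_p[y,z]/(y_1z_1+y_2z_2)\big).
\]
The second factor is supported at $(y,z)$ and has infinite dimensional socle \cite[Section 3]{Har}. So at $\q=\p+(y,z)$, the module $Q_\q$ is supported only at the maximal ideal and has a quotient that is not Artinian. Its socle is therefore infinite dimensional, and (iv) fails.
\end{proof}

\end{document}
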